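\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\RR{\widehat{\mathbb R}}
\def\im{{\rm Im}\,}
\def\re{{\rm Re}\,}
\def\qed{\hfill$\Box$\vspace{.1in}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\sffamily

\title{Wiman's problem for real meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a real meromorphic function in the plane such that $f$ and $f''$ have only real zeros. Nothing is assumed about $f'$, the growth of $f$, or the position and multiplicity of the poles. It is shown that $f$ lies in the Laguerre-P\'olya class, or is a rational function of explicit form, or behaves like the tangent. In the last case $f$ is exponentially close to a non-real linear function in sectors of the upper half-plane, and its distinct poles in the closed half-plane are asymptotic to an arithmetic progression. The multiplicities of these poles, and which of them are real, can be prescribed at will.\\
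Keywords: meromorphic function, non-real zeros, Newton function.
MSC 2020: 30D30, 30D35.
\end{abstract}

\section{Introduction}

A meromorphic function in the plane is real if its values on $\R$ lie in $\RR=\R\cup\{\infty\}$. Wiman conjectured that a real entire function $f$, for which $f$ and $f''$ have only real zeros, must lie in the Laguerre-P\'olya class $LP$, the closure of the set of real polynomials with real zeros. This was established through the work of Levin and Ostrovskii \cite{LeO}, Sheil-Small \cite{SS}, and Bergweiler, Eremenko and Langley \cite{BEL}. The subject of the present paper is the same question for functions with poles.

Hinkkanen \cite{Hin1,Hin2,Hin3} found the meromorphic functions which, together with \emph{all} their derivatives, have only real zeros. These have at most two distinct poles. When only two derivatives are involved there may be infinitely many poles, and work has centred on a conjecture of Hellerstein, Shen and Williamson \cite{HSW}. This concerns real transcendental $f$ with at least one pole, all poles being real and simple, such that $f$, $f'$ and $f''$ have only real zeros, and asserts that $f(z)=C\tan(az+b)+Dz+E$. It has been verified when $f'$ has no zeros \cite{HSW}, when $f$ maps the upper half-plane $H^+$ into itself \cite{La17}, and when the zeros and poles of $f$ interlace \cite{La21}.

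Much less is known about other kinds of poles. Langley \cite{La22} allowed real poles of any multiplicity, and determined all real $f$ such that $f$ and $f'$ have only real zeros and $f''/f$ has no zeros at all. He also proved that $f''$ has infinitely many non-real zeros if $f$ is real, of infinite order, with finitely many non-real zeros and poles, and either the zeros or the poles have finite exponent of convergence \cite{La21}. Multiple poles do produce further examples \cite{Hin4}, such as $\frac13\tan^3z-\tan z$ (see \cite{La17}). All these results on the second derivative permit at most finitely many non-real poles, and all need some further hypothesis. The following theorem needs neither restriction. Here and below, ``in sectors'' means as $z\to\infty$ with $\delta<\arg z<\pi-\delta$, for every $\delta>0$.

\begin{thm}\label{thm1}
Let $f$ be a real meromorphic function in the plane such that $f$ and $f''$ have no zeros in $\C\setminus\R$. Then one of the following holds.\\
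(i) $f$ belongs to $LP$.\\
(ii) There exist $a,b\in\R$, with $a\neq0$, such that $f(az+b)=P(z)/Q(z)$, where
\begin{equation}\label{rat}
Q(z)=z^m\quad\hbox{or}\quad Q(z)=(z^2+1)^m,\qquad m\geq1,\qquad \deg P\leq\deg Q+1,
\end{equation}
and $P$ is a real polynomial, prime to $Q$, with only real zeros.\\
(iii) There exist $c>0$ and $A,B\in\C$, not both real, such that
\begin{equation}\label{asym}
\log|f(z)-Az-B|\sim-c\,\im z\quad\hbox{in sectors.}
\end{equation}
Moreover, $f$ has infinitely many zeros, and its distinct poles in the closed upper half-plane can be labelled $p_j$, $j\in\Z$, so that
\begin{equation}\label{poles}
p_j\sim\frac{2\pi j}{c}\quad\hbox{as $j\to\pm\infty$.}
\end{equation}
\end{thm}

Thus if $f$ is real and transcendental and has a pole, then $ff''$ has a non-real zero whenever the distinct poles are too sparse, or too dense, or have real parts bounded on one side, or include infinitely many in a sector away from $\R$. The functions in (ii), and the non-linear functions in (i), all satisfy the hypotheses. Conclusion (iii) is necessary but not sufficient. The next theorem shows that it cannot be replaced by a finite list of elementary forms, even when $f'$ too has only real zeros.

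\begin{thm}\label{thm2}
Let $m_j$, $j\in\Z$, be any positive integers and let $J\subseteq\Z$. Then there exists a real meromorphic function $f$ such that $f$, $f'$ and $f''$ have only real zeros, and the poles $p_j$ of $f$ in the closed upper half-plane, listed in order of increasing real part, satisfy the following: $p_j$ has multiplicity $m_j$, and is real if and only if $j\in J$.
\end{thm}

By (\ref{poles}), the Nevanlinna characteristic of such a function can grow arbitrarily fast, whereas functions in $LP$ have order at most $2$. For zero-free functions, however, Theorem \ref{thm1} immediately gives an explicit answer.

\begin{cor}\label{cor1}
Let $g$ be a non-constant real entire function. Then $(1/g)''$ has only real zeros if and only if, for some real $a\neq0$ and $b$, the function $g(az+b)$ is a constant multiple of $e^z$, $e^{z^2}$, $z^m$ or $(z^2+1)^m$, where $m\geq1$.
\end{cor}

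The results on reciprocals in \cite{HW,La21,Rossi} assume that $g$ has at most finitely many non-real zeros. The finer question raised in \cite{HSW}, of identifying the functions in (iii) whose poles are all real and simple, is not pursued here.

The proof of Theorem \ref{thm1} uses the Newton function $F=z-f/f'$ and the sets where $\pm\im F>0$, following Sheil-Small \cite{SS}, and applies the Denjoy-Wolff theorem to branches of $F^{-1}$, as in \cite{La22}. The usual proof of the Tsuji estimate for $f'/f$ is not available when there are infinitely many non-real poles. Its place is taken by a lower bound for the spherical derivative of $F$ and a $\bar\partial$-argument (Lemmas \ref{growth} and \ref{remote}); the latter does the work for which \cite{BEL} used the method of Bergweiler and Eremenko \cite{BE}. The other main ingredient is that $\arg f'$ is monotone along the curves where $F$ is real, and that its variation there can be computed exactly (Section \ref{faces}). The entire case is not assumed, and is reproved along the way.

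\section{Examples}

\subsection{The functions in (ii)}

If $M(z)=(az+b)/(a'z+b')$ has real coefficients and determinant $1$, then $g(z)=(a'z+b')f(M(z))$ satisfies $g''(z)=(a'z+b')^{-3}f''(M(z))$. Let $f=P/Q$ be as in (ii). If $Q=z^m$ then $M(z)=-1/z$ makes $g$ a polynomial with real zeros, and so $f''$ has only real zeros.

Now let $Q=(z^2+1)^m$ and $n=\deg P$. If $n<2m$ then $f''$ has $n+2$ zeros, and Rolle's theorem on $[-\infty,+\infty]$ accounts for all of them. If $n=2m$ there are at most $n+1$ zeros, and Rolle's theorem accounts for $n$, so again all are real. The case $n=2m+1$ reduces to these on choosing $M$ to fix $\pm i$ and send $\infty$ to a zero of $P$.

\subsection{Elementary functions in (iii)}

The proof will distinguish whether $\beta=-B/A$ lies in $\RR$, in $H^+$, or in the lower half-plane $H^-$. All three cases occur: the functions $\tan z$, $z\cot z$, $\tan z-z$ and $\tan z+z$ satisfy the hypotheses of Theorem \ref{thm1} (for the second see \cite{La21}), and have $\beta=\infty$, $0$, $i$ and $-i$ respectively. An example with infinitely many poles, none of them real, is given for $1<a\leq2$ by
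$$
f(z)=\frac{\sin z}{a+\cos z},\qquad f'(z)=\frac{1+a\cos z}{(a+\cos z)^2},\qquad
f''(z)=\frac{(2-a^2+a\cos z)\sin z}{(a+\cos z)^3}.
$$

\subsection{Proof of Theorem \ref{thm2}}

Rational functions from (ii) will be grafted into the poles of the cotangent by quasiconformal surgery. Let $Q_j=z^{m_j}$ for $j\in J$, and $Q_j=(z^2+1)^{m_j}$ otherwise. Let $P_j$ be monic, of degree $\deg Q_j-1$, with simple positive zeros, and put $R_j=P_j/Q_j$. Then $R_j(z)=1/z+O(|z|^{-2})$ at infinity, and Rolle's theorem shows that all zeros of $R_j'$ and $R_j''$ are real and simple.

Let $\kappa$ be a smooth real function, equal to $1$ on $[0,1/20]$ and to $0$ on $[1/10,\infty)$, and let $\varepsilon_j>0$. On the neighbourhood of $j\pi$ where $\tau=\tan\zeta$ has $|\tau|<1/10$, define $G$ by
$$
\frac1{G(\zeta)}=\tau+\kappa(|\tau|)\left(\frac{\varepsilon_j}{R_j(\tau/\varepsilon_j)}-\tau\right),
$$
and put $G(\zeta)=\cot\zeta$ elsewhere. For $|\tau|\geq1/40$ the bracket and its derivative tend to $0$ with $\varepsilon_j$. Given a small $\delta>0$, take the $\varepsilon_j$ so small that $|G(\zeta)-\cot\zeta|<\delta$ for $|\tau|\geq1/40$, while on the annuli $1/40\leq|\tau|\leq1/10$ the map $G$ is locally injective, with complex dilatation of modulus less than $\delta$. Then $G=f\circ\varphi$, where $f$ is real meromorphic and $\varphi$ is a quasiconformal homeomorphism of $\C$, symmetric about $\R$ and increasing on $\R$ \cite{Ahl}. The zeros of $f$ and $f'$ are real, and the poles have the required multiplicities and are real exactly for $j\in J$.

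Wherever $G$ is meromorphic $\varphi$ is conformal, and
\begin{equation}\label{chain}
f''(\varphi)\,(\varphi')^2=G''-G'\varphi''/\varphi'.
\end{equation}
For $|\im\zeta|\geq5$, Koebe's theorem gives $|\varphi''/\varphi'|\leq1<2|\cot\zeta|=|G''/G'|$, so that $f''(\varphi(\zeta))\neq0$. To deal with the remaining strip, set
$$
\varphi_j(\zeta)=\frac{\varphi(j\pi+\zeta)-\varphi(j\pi)}{\varphi(j\pi+1)-\varphi(j\pi)},\qquad f_j(z)=G(j\pi+\varphi_j^{-1}(z)),
$$
so that $f_j$ is $f$ composed with a real linear map. As $\delta\to0$ the $\varphi_j$ tend locally uniformly to the identity, uniformly in $j$. Hence for small $\delta$ the poles are correctly ordered, and $f_j$ is close to $\cot z$ on a neighbourhood of the set given by $|\re z|\leq2$, $|\im z|\leq6$, $|z|\geq1/30$. In this set $f_j''$ has one zero near each of $\pm\pi/2$, real by symmetry, and no others. By the argument principle $f_j''$ has three more poles than zeros in $|z|<1/30$, and so as many zeros there as $R_j''$ has in $\C$.

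Finally, $|\varphi''/\varphi'|$ is bounded by an absolute constant for $|\tau|<1/40$. At $\tau=\varepsilon_ju$ the right-hand side of (\ref{chain}) is therefore $\varepsilon_j^{-3}(R_j''(u)+o(1))$ as $\varepsilon_j\to0$, uniformly in the other parameters. If $\varepsilon_j$ is small enough then each sign change of $R_j''$ at a zero produces a real zero of $f_j''$ in $|z|<1/30$, and this accounts for all of them.
\qed

\section{Lemmas required for Theorem \ref{thm1}}

From now on $z=x+iy$, and $C$ denotes positive constants, not necessarily the same at each occurrence.

\begin{lem}[\cite{BLa}]\label{normal}
The functions $g'/g$, where $g$ is meromorphic on a given domain and $g$ and $g''$ have no zeros there, form a normal family.
\end{lem}

The next lemma recalls the Nevanlinna representation \cite[Ch. II]{Don}. By reflection it also applies to maps of $H^-$ into itself.

\begin{lem}\label{nev}
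Let $g$ be analytic on $H^+$, with $\im g\geq0$. Then there exist $\lambda\geq0$ and a positive measure $\nu$ on $\R$ such that
\begin{equation}\label{rep}
\frac{\im g(w)}{\im w}=\lambda+\int\frac{d\nu(t)}{|t-w|^2},\qquad\lim_{R\to+\infty}\frac{g(Rw)}R=\lambda w .
\end{equation}
Here $\pi\,d\nu=\im g\,dt$ on any open interval to which $g$ extends continuously, and $\nu(\{t\})$ is the limit of $(t-w)g(w)$ as $w\to t$ vertically. If $g(i\tau)\to0$ and $\im g(i\tau)=O(1/\tau)$ as $\tau\to+\infty$, then $\nu$ is finite, $g(w)=\int d\nu(t)/(t-w)$, and $-i\tau g(i\tau)\to\nu(\R)$.
\end{lem}

If $\phi:H^+\to H^+$ is analytic, and is neither the identity nor an elliptic M\"obius map, then its iterates converge to a point $p\in H^+\cup\RR$, the Denjoy-Wolff point \cite{Sha}. Part (b) below is a form of the formula of Berkson and Porta \cite{BP}, and (c) is a form of the well known continuity of the Denjoy-Wolff point.

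\begin{lem}\label{dw}
Let $\phi$ and $p$ be as above and let $\lambda$ be as in (\ref{rep}) for $\phi$.\\
(a) If $p=\infty$ then $\lambda\geq1$ and $\im\phi(w)\geq\im w$ on $H^+$.\\
(b) If $p\neq\infty$ then $\lambda<1$, and $g(w)=(w-p)(w-\bar p)/(w-\phi(w))$ is analytic on $H^+$, with $\im g\geq0$.\\
(c) If a sequence of such maps has $\phi_n(i)\to a\in\RR$, then their Denjoy-Wolff points tend to $a$.
\end{lem}
\textit{Proof.} Part (a) and the inequality $\lambda<1$ belong to the Julia-Wolff theorem \cite{Sha}. For finite $p$ the lemmas of Schwarz and Julia give $E(\phi(w))\leq E(w)$, where $E(w)=|w-p|^2/\im w$. Taking $w=i$ and using (a) yields (c). The function $E$ is convex on $H^+$, and so its derivative at $w$ in the direction $X=\phi(w)-w$ is non-positive. This derivative is $-\im\big(X\,\overline{(w-p)(w-\bar p)}\big)/(\im w)^2$, whence $\im(-1/g)\geq0$.
\qed

\begin{lem}\label{dca}
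There do not exist non-constant continuous subharmonic functions $u_1,u_2\geq0$ on $\C$, both vanishing off $H^+$, such that $u_1u_2\equiv0$ and $u_k(z)\leq C(1+|z|^2)/y$ on $H^+$.
\end{lem}
\textit{Proof.} Let $z\in H^+$ and $r>2|z|+1$. Harmonic measure at $z$, for the upper half-disc of radius $r$, is at most $C(y/r)\sin\theta\,d\theta$ on the semicircle. Since $u_k(re^{i\theta})\leq Cr/\sin\theta$, it follows that $u_k(z)\leq Cy$. But $u_1$, $u_2$ and $\max\{-y,0\}$ are positive on three disjoint sets, and so their maximum has order at least $3/2$, by the subharmonic Denjoy-Carleman-Ahlfors theorem \cite[Ch. 8]{Hay7}.
\qed

\section{Proof of Theorem \ref{thm1}: the Newton function}

Let $f$ satisfy the hypotheses of Theorem \ref{thm1}, and set
\begin{equation}\label{newton}
F(z)=z-\frac{f(z)}{f'(z)},\qquad\hbox{so that}\qquad F'=\frac{ff''}{(f')^2},\qquad\frac{f''}{f'}=\frac{F'}{z-F}.
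\end{equation}
Then $F$ is real and non-constant. Its finite fixpoints are the zeros and poles of $f$, with multiplier $1-1/n$ at a zero of multiplicity $n$ and $1+1/m$ at a pole of multiplicity $m$. Non-real zeros of $f'$ are simple, and so $F$ is locally univalent on $H^+$. Write $F^\#=|F'|/(1+|F|^2)$. The proof of the first lemma is modelled on Hayman's growth estimate for uniformly normal families \cite{Hay55}.

\begin{lem}\label{growth}
The inequality $\log(1/F^\#(z))\leq C(1+|z|^2)/y$ holds on $H^+$.
\end{lem}
\textit{Proof.} Let $\varrho$ be the hyperbolic distance in $H^+$, so that $2\cosh\varrho(z,i)=(1+|z|^2)/y$. For $z\in H^+$ the Newton function of $f(x+y\zeta)$ is $F_z(\zeta)=(F(x+y\zeta)-x)/y$. By Lemma \ref{normal} the $F_z$ form a normal family on $H^+$. Marty's theorem then gives $C_0$ such that $v(z)=\log(C_0/F_z^\#(i))\geq1$ for all $z$. If $\zeta=\xi+i\eta$, $z'=x+y\zeta$ and $w=F_z(\zeta)$, then
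$$
\frac{F_{z'}^\#(i)}{F_z^\#(\zeta)}=\eta\cdot\frac{\eta(1+|w|^2)}{\eta^2+|w-\xi|^2},
$$
and each factor lies between $e^{-\varrho(\zeta,i)}$ and $e^{\varrho(\zeta,i)}$. Hence
\begin{equation}\label{frame}
|v(x+y\zeta)+\log F_z^\#(\zeta)|\leq2\varrho(\zeta,i)+C .
\end{equation}
Let $G_z$ be $F_z$ followed by a rotation of the sphere taking $F_z(i)$ to $0$. On any disc where $|G_z|\leq1$, the function $\log|G_z'|$ is harmonic and $F_z^\#\leq|G_z'|\leq2F_z^\#$.

By normality, $|G_z|\leq1$ and $|G_z'|\leq C$ on a fixed disc about $i$. Harnack's inequality and (\ref{frame}) give $v(z)\leq Cv(z')$ whenever $\varrho(z,z')$ is small enough. Thus there exists $K\geq1$ with $v(z)\leq Ce^{K\varrho(z,z')}v(z')$ for all $z,z'\in H^+$.

This can now be sharpened. Let $v(z)$ be large and put $r=\kappa\log v(z)$, where $\kappa=1/(2K)$. On the disc $\varrho(\zeta,i)<r$, whose Euclidean diameter is less than $e^r$, the last estimate gives $v(x+y\zeta)\geq v(z)^{1/2}/C$, and so $F_z^\#\leq e^{-2r}$ by (\ref{frame}). Therefore $|G_z|\leq1$ and $|G_z'|<1$ on this disc. Harnack's inequality for $-\log|G_z'|$, between $i$ and a point at distance at most $1$, has constant at most $e(1+Ce^{-r})$. In view of (\ref{frame}) this gives
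$$
v(z)\leq e\left(1+Cv(z)^{-\kappa}\right)v(z')\quad\hbox{for $\varrho(z,z')\leq1$,}
$$
and after increasing $C$ this holds whether $v(z)$ is large or not. Take $z_0=i,z_1,z_2,\ldots$ with $\varrho(z_{n-1},z_n)\leq1$, and set $a_n=\max\{1,e^{-n}v(z_n)\}$. Then $a_n\leq(1+Ce^{-\kappa n})a_{n-1}$, so that $a_n\leq C$. Hence $v(z)\leq Ce^{\varrho(z,i)}$, and the lemma follows from (\ref{frame}), since $F_i=F$.
\qed

Let $\sigma$ be the length metric defined by $F^\#|dz|$ on the closed upper half-plane. The function $F$ extends continuously to the completion of this space. The points added in the completion will be called \emph{singularities}: each is the limit of a path of finite $\sigma$-length, which tends to infinity in $\C$. Call a singularity $s$ \emph{remote} if $\sigma(s,\R)>0$, as is certainly the case when $F(s)\notin\RR$.

\begin{lem}\label{remote}
There is at most one remote singularity.
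\end{lem}
\textit{Proof.} Let $s$ be remote and let $0<\varepsilon<\min\{\sigma(s,\R),\pi/4\}$. Set $\eta(z)=\max\{\varepsilon-\sigma(z,s),0\}$ on $H^+$, and $\eta=0$ elsewhere. Then $\eta$ is locally Lipschitz, vanishes near $\R$, and has $|\nabla\eta|\leq F^\#$ almost everywhere. Let $G$ be $F$ followed by a rotation taking $F(s)$ to $0$. On the support of $\eta$ it satisfies $|G|\leq1$ and $0<F^\#\leq|G'|\leq2F^\#$. Hence $h=\eta/G'$, extended by $0$, is locally Lipschitz on $\C$, and $|\bar\partial h|\leq1$ almost everywhere. The area integral
$$
k(z)=-\frac1\pi\iint_\C\bar\partial h(\zeta)\,\frac{z(z-1)}{\zeta(\zeta-1)(\zeta-z)}
$$
is continuous, solves $\bar\partial k=\bar\partial h$, and is $O(|z|\log|z|)$ at infinity (compare \cite[Ch. V]{Ahl}). By Weyl's lemma $g=h-k$ is entire.

Suppose that $g$ is a polynomial. Since $h=0$ on $H^-$, its degree is at most $1$, and so $h(z)=O(|z|\log|z|)$. Then $F^\#(z)\geq1/(C|z|\log|z|)$ on the tail of any path tending to $s$, and no such path can have finite $\sigma$-length. Thus $g$ is transcendental.

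Choose $C_1$ with $|k(z)|<C_1|z+i|^2$ for $y\geq0$. Put $u=\log^+(|g|/(C_1|z+i|^2))$ on $H^+$, and $u=0$ elsewhere. Then $u$ vanishes wherever $\eta$ does, is subharmonic in $\C$, and is non-constant because $g$ is transcendental. Lemma \ref{growth} gives $u\leq C(1+|z|^2)/y$. Two remote singularities would, for small $\varepsilon$, supply two such functions with disjoint supports, contrary to Lemma \ref{dca}.
\qed

\begin{lem}\label{tract}
Let $M$ be a M\"obius map and $\beta=M(0)$. Suppose that $\Phi$ maps the domain $\im\zeta>C\log(2+|\re\zeta|)$ univalently into $H^+$, that $F(\Phi(\zeta))=M(e^{i\zeta})$, and that $\Phi(i\tau)\to\infty$ as $\tau\to+\infty$. Then there exists $c>0$ such that
\begin{equation}\label{lin}
\Phi(R\zeta)/R\to\zeta/c\quad\hbox{locally uniformly on $H^+$ as $R\to+\infty$.}
\end{equation}
Furthermore, (\ref{asym}) holds, with $(A,B)\neq(0,0)$ and $\beta=-B/A$. In sectors, $f'\to A$ and $zf'-f\to-B$, while $F(z)/z$ tends to $0$ or $\infty$.
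\end{lem}
\textit{Proof.} Koebe's distortion theorem gives $\log|\Phi'(i\tau)|=O(\log\tau)$, and so $\log F^\#(\Phi(i\tau))\sim-\tau$. Lemma \ref{growth} then yields $\im(-1/\Phi(i\tau))=O(1/\tau)$. For large $C_1$, the map $\zeta+iC_1\log(C_1-i\zeta)$ sends $H^+$ into the domain of $\Phi$, preserves the imaginary axis, and is asymptotic to $\zeta$. Compose it with $-1/\Phi$ and apply the last part of Lemma \ref{nev}. This gives $\Phi(i\tau)\sim i\tau/c$, where $c=\nu(\R)>0$, and (\ref{lin}) follows from Vitali's theorem.

In sectors, therefore, $\Phi^{-1}$ is defined, $\Phi^{-1}(z)\sim cz$ and $(\Phi^{-1})'(z)\to c$. Put $h=f/(z-\beta)$ if $\beta\neq\infty$, and $h=f$ if $\beta=\infty$. Then $L=h'/h$ is given respectively by
$$
L=\frac{F-\beta}{(z-F)(z-\beta)},\qquad L=\frac1{z-F},
$$
and in both cases $L'/L\to ic$ in sectors. Thus $\log|L|\sim-cy$ and $\int_z^{z+i\infty}L\sim iL(z)/c$. It follows that $h$ tends in sectors to some $h_0\in\C\setminus\{0\}$, with $\log|h-h_0|\sim-cy$. This is (\ref{asym}), with $(A,B)=(h_0,-\beta h_0)$ or $(0,h_0)$, and Cauchy's estimate gives the limits involving $f'$.
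\qed

\section{The components of $W^\pm$}\label{faces}

Let $W^\pm=\{z\in H^+:F(z)\in H^\pm\}$. In the spirit of the nets of \cite{EG}, components of $W^+$ and $W^-$ will be called positive and negative \emph{faces}, and components of $H^+\cap F^{-1}(\RR)$ will be called \emph{edges}. A face is \emph{ordinary} if $F$ maps it conformally onto $H^\pm$.

\begin{lem}\label{cover}
At most one face is not ordinary. If there is such an exceptional face $U$, then $F:U\to H^\pm\setminus\{\beta\}$ is a universal covering, for some $\beta\in H^\pm$.
\end{lem}
\textit{Proof.} Continuation of a branch of $F^{-1}$ with values in a face, along a line segment in $H^\pm$, can only be halted by a remote singularity. By Lemma \ref{remote} this can happen over at most one value $\beta$. Hence a face is ordinary unless it becomes, after deletion of any $\beta$-points, a covering space of $H^\pm\setminus\{\beta\}$. If this covering has finite degree $n$ then its puncture is a $\beta$-point of $F$ in $H^+$ of multiplicity $n$, so that $n=1$ and the face is ordinary. Otherwise the covering is universal, and determines a remote singularity at positive distance from all other faces. This can occur for only one face.
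\qed

In particular, all faces are simply connected, and so no edge is a closed curve in $H^+$. Each edge separates $H^+$ and borders one positive and one negative face, and a bounded set meets only finitely many edges. In each direction an edge tends either to infinity or to a real multiple point of $F$. Call it an \emph{arch}, a \emph{ray} or a \emph{line} according as it tends to infinity in neither, one or both of its directions. The two endpoints of an arch may coincide.

Let $V$ be an ordinary face and $\phi:H^\pm\to V$ the inverse of $F$. The cluster set of $\phi$ at $t\in\RR$ is a connected subset of $F^{-1}(\{t\})\cup\{\infty\}$, and so $\phi$ extends continuously to $\RR$, as a map into the sphere. The points $t$ with $\phi(t)=\infty$ are the \emph{ends} of $V$; they form a closed set of measure zero. Write $\lambda(V)$ for the limit of $\phi(w)/w$ along the imaginary axis, so that $\lambda(V)\geq0$ for positive faces and $\lambda(V)\leq0$ for negative ones. If $\lambda(V)\neq0$ then $V$ contains $iy$ for all large $y$, and so this happens for at most one face.

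Define the \emph{weight} of an edge $e$, or of part of one, by
\begin{equation}\label{weight}
\omega(e)=\frac1\pi\int_e\frac{y\,|dF|}{|z-F|^2},
\end{equation}
and let $\omega(V)$ be the total weight of the edges bordering $V$. The closure of an edge contains no poles or multiple zeros of $f$. Hence $f'$ and $zf'-f=Ff'$ are finite on it, do not both vanish, and have a common argument $\theta$ modulo $\pi$, which is $0$ at real endpoints. By (\ref{newton}), $d\theta=-y\,dF/|z-F|^2$. Thus $\theta$ is strictly monotone along $e$, with total variation $\pi\omega(e)$. In particular, \emph{the weight of an arch is a positive integer}.

\begin{lem}\label{neg}
Let $V$ be an ordinary negative face, and let $\nu$ be the image under $F$ of the weight on its edges. Then
\begin{equation}\label{cauchy}
\frac1{\phi(w)-w}=\int\frac{d\nu(t)}{t-w},\qquad\omega(V)=\frac1{1-\lambda(V)}\leq1 .
\end{equation}
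If $V$ is bordered by an arch $e$, then $V$ is one of the two components of $H^+\setminus e$.
\end{lem}
\textit{Proof.} The function $\chi(w)=1/(\phi(w)-w)$ maps $H^-$ into itself, and $|\chi(w)|\leq1/|\im w|$. By Lemma \ref{nev} it is the Cauchy integral of a measure of mass $1/(1-\lambda(V))$. It is continuous on $\R$ except at fixpoints $t$ of $\phi$. These are isolated, and are multiple points of $F$, because a real point with $F'>0$ cannot lie on $\partial V$. Thus $\chi(w)=O(|w-t|^{-1/2})$ near $t$, and the measure has no atoms. Its density is $-\im\chi/\pi$, which agrees with (\ref{weight}). If $V$ is bordered by an arch then there is no weight left for any other edge.
\qed

A bounded negative face will be called a \emph{cap}. By Lemma \ref{neg} its boundary consists of one arch, of weight $1$, and a real segment, its \emph{base}.

\begin{lem}\label{pos}
Let $V$ be an ordinary positive face. If $\overline V$ contains no pole of $f$, then $\lambda(V)\geq1$ and $\im F(z)\leq y$ on $V$. Otherwise $\overline V$ contains exactly one pole $p$, which is the Denjoy-Wolff point of $\phi$. In this case $\lambda(V)<1$ and
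\begin{equation}\label{count}
\omega(V)+\sum(n-1)=d(m+1)-\frac1{1-\lambda(V)}.
\end{equation}
Here $m$ is the multiplicity of $p$, the sum is over the multiplicities $n$ of the zeros of $f$ on $\partial V$, and $d=1$ if $p$ is real, while $d=2$ otherwise.
\end{lem}
\textit{Proof.} Since $F$ has no fixpoint with multiplier of modulus $1$ in $H^+$, Lemma \ref{dw} applies to $\phi$. A pole in $\overline V$ is an attracting fixpoint of $\phi$, and so is the Denjoy-Wolff point. Conversely, a finite Denjoy-Wolff point is a fixpoint of $F$ which is not attracting for $F$, and so is a pole of $f$. Only (\ref{count}) remains to be proved.

Apply Lemma \ref{nev} to the function $g$ of Lemma \ref{dw}(b), for which $g(w)/w\to1/(1-\lambda(V))$. Away from the fixpoints of $\phi$, its measure is $|t-p|^2$ times the image of the weight. There is no atom at $p$ or at a simple zero of $f$. At a zero $t$ of multiplicity $n\geq2$ there is an atom of mass $(n-1)|t-p|^2$, because $\phi'(t)=n/(n-1)$. Finally, $g(w)\sim(m+1)(w-\bar p)$ as $w\to p$, and letting $w\to p$ vertically in (\ref{rep}) gives (\ref{count}).
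\qed

Every pole of $f$ in the closed upper half-plane lies in the closure of exactly one positive face. Next, a simple curve in $H^+$ which tends to infinity in both directions \emph{cuts off} a domain, namely the component of its complement which does not meet $\R$.

\begin{lem}\label{lines}
Suppose that the domain $D$ cut off by a line $\ell$ contains no exceptional face. Then $D$ is a face, $F(\ell)$ is $\RR$ with one point removed, and the face on the other side of $\ell$ is exceptional.
\end{lem}
\textit{Proof.} If $D$ is a face then the complement of the arc $F(\ell)$ consists of ends, and so is a single point. An ordinary face on the other side would then also have $\ell$ as its whole boundary, which is impossible since it lies in $H^+$.

Assume now that $D$ is not a face. All edges in $D$ are lines and, by what has just been shown, none of them cuts off a single face. Hence there are lines $\ell_1,\ell_2,\ldots$ in $D$, cutting off domains $D_1\supset D_2\supset\ldots$, and faces $V_k\subseteq D_k\setminus D_{k+1}$, of alternating sign, with $V_k$ bordered by $\ell_k$ and $\ell_{k+1}$. Infinitely many $V_k$ are positive and have $\lambda(V_k)=0$. Each of these contains a non-real pole and has no zeros of $f$ on its boundary, so that $\omega(V_k)\geq3$ by (\ref{count}). By Lemma \ref{neg} it has at least three edges, and hence an end $t$ outside the closure of $F(\ell_k)$.

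This end determines a singularity $s_k$, a limit of points of $V_k$, with $F(s_k)=t$. Since every path leaving $D_k$ crosses $\ell_k$, the singularity $s_k$ is at positive distance from the complement of $D_k$. Thus the $s_k$ are remote and distinct, which contradicts Lemma \ref{remote}.
\qed

\section{The case where every face is ordinary}\label{ordinary}

Assume in this section that there is no exceptional face. Then there are no lines, by Lemma \ref{lines}.

\begin{prop}
If there is at most one positive face then $f$ satisfies (i) or (ii).
\end{prop}
\textit{Proof.} If $f$ is entire then Lemma \ref{pos} gives $\im F(z)\leq y$ throughout $H^+$. This says that $\im(f'/f)\leq0$ on $H^+$, which is the classical characterisation of $LP$ \cite{Le,SS}.

If $f$ is not entire then it has exactly one pole in the closed upper half-plane, and the positive face $V$ has $\lambda(V)<1$ and $\omega(V)<\infty$. Every edge borders $V$, and all negative faces but at most one have weight $1$. Hence there are finitely many faces, so that $F$ takes each non-real value finitely often. Thus $F$ and $f'/f$ are rational. Let $\mu$ be the limit of $zf'(z)/f(z)$ at infinity. If $\mu=\infty$ then $F(z)\sim z$ and $\lambda(V)=1$, which is impossible. So $f$ is rational, and $\mu$ is the degree of its numerator minus that of its denominator. If $\mu\geq2$ then $\lambda(V)=\mu/(\mu-1)>1$, again impossible. This gives (ii).
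\qed

Suppose now that there are at least two positive faces. Then some negative face has two edges. By Lemma \ref{neg} these are rays, with weights in $(0,1)$. Because a ray exists, the outside of an arch cannot be a face, and so every arch bounds a cap. The rays can be labelled $\gamma_k$ from left to right by consecutive integers, and each face which is not a cap lies between two consecutive rays, or beyond a first or last ray.

No face has two ends, since the image under $\phi$ of a geodesic joining them would cut off a domain containing a line. It follows that $F$ has the same limit $\beta\in\RR$ along all the rays, and that $\beta$ is the only end of each face other than the caps.

\begin{lem}\label{fan}
Every face has $\lambda(V)=0$. The rays form a sequence $\gamma_k$, $k\in\Z$, and their weights are alternately $\omega_0$ and $1-\omega_0$, for some $\omega_0\in(0,1/2]$.
\end{lem}
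\textit{Proof.} If $V$ is a cap, or if $\beta\neq\infty$, then $\phi(\infty)$ is finite and $\lambda(V)=0$. If $\beta=\infty$ then the inverse maps of the two faces bordering a ray agree on a real half-line. Together they map a slit plane analytically into $H^+$, and so they are $O(|w|^{1/2})$ on the imaginary axis, by Schwarz' lemma. Again $\lambda(V)=0$.

By (\ref{cauchy}) and (\ref{count}) every face now has integer weight, and so the weights of the one or two rays bordering it have an integer sum. Since one ray has non-integer weight, so have all, and there is no first or last ray. Each weight is at most $1$, by Lemma \ref{neg}.
\qed

Put $M(u)=\beta+u$ if $\beta\neq\infty$, and $M(u)=-1/u$ otherwise. Label the rays so that the positive face $V_j$ lies between $\gamma_{2j}$ and $\gamma_{2j+1}$, and let $p_j$ be the pole in its closure. Define $\Phi(\zeta)=\phi(M(e^{i\zeta}))$ for $k\pi<\re\zeta<(k+1)\pi$, using the face between $\gamma_k$ and $\gamma_{k+1}$. These maps fit together along the rays, and make $\Phi$ univalent on
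$$
\Sigma=\C\setminus\bigcup_{k\in\Z}\{k\pi+i\tau:\tau\leq\rho_k\},
$$
where $\rho_k$ is the least non-negative number such that $M(e^{i(k\pi+i\tau)})\in F(\gamma_k)$ for all $\tau>\rho_k$.

\begin{lem}\label{slits}
The $\rho_k$ satisfy $\rho_k\leq C\log(2+|k|)$.
\end{lem}
\textit{Proof.} Let $\beta$ be finite. If $\rho_k>0$ then $|F-\beta|<1$ on all of $\gamma_k$, and (\ref{weight}) gives $\pi\omega_0\leq\sup_{\gamma_k}|z-F|^{-1}$. Since the $\gamma_k$ leave every bounded set, this can hold for only finitely many $k$.

Now let $\beta=\infty$. It is enough to treat those $k$ with $\rho_k=\max\{\rho_l:|l|\leq|k|\}>0$. Then $|F|\geq R=e^{\rho_k}$ on $\gamma_k$. For the negative face bordering $\gamma_k$, the measure $\nu$ in (\ref{cauchy}) has mass $1$, of which at least $\omega_0$ lies on $|t|\geq R$. Hence
$$
\left|\frac{iR}{\phi(-iR)+iR}\right|\leq\int\frac{R\,d\nu(t)}{|t+iR|}\leq1-\omega_0\left(1-2^{-1/2}\right),
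$$
and so $|\phi(-iR)|\geq R/C$. In other words $\log|\Phi(\zeta_k)|\geq\rho_k-C$, where $\zeta_k$ is one of the points $(k\pm1/2)\pi+i\rho_k$.

Now $\Sigma$ contains the vertical strip of width $\pi$ centred at $\zeta_k$, as well as the half-strip $|\re\zeta|<(|k|+1)\pi$, $\im\zeta>\rho_k$. The hyperbolic distance in $\Sigma$ from $\zeta_k$ to $i(\rho_k+1)$ is therefore at most $C\log(2+|k|)$. The distance from a fixed point to $i\tau$ is $o(\tau)$ as $\tau\to+\infty$, because the Euclidean distance from $i\tau$ to $\partial\Sigma$ tends to infinity. Since $\Phi(\Sigma)\subseteq H^+$, Schwarz' lemma gives $\log|\Phi(\zeta_k)|\leq\rho_k/2+C\log(2+|k|)$, and the result follows.
\qed

Lemma \ref{tract} now applies, and delivers (\ref{asym}). Along $\gamma_0$ the pair $(f',zf'-f)$ tends to $(A,-B)$, while its common argument $\theta$ tends to $\pm\pi\omega_0$ modulo $\pi$. Hence $A$ and $B$ are not both real. The other assertions of (iii) will be proved in Section \ref{end}.

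\section{The case of a non-real asymptotic value}\label{exceptional}

Assume in this section that the exceptional face $U$ exists. Then there is a conformal map $\Phi:H^+\to U$ with
$$
F(\Phi(\zeta))=T(\zeta)=\re\beta+(\im\beta)\tan(\zeta/2).
$$
Since $F\neq\beta$ on $\overline U$, Lemma \ref{tract} applies. It gives (\ref{asym}), and $A$ and $B$ are not both real because $\beta=-B/A$. As with ordinary faces, $\Phi$ extends continuously to $\R$, and is infinite only on a closed set of measure zero.

\begin{lem}\label{noends}
The function $\Phi$ is finite on $\R$, and tends to infinity with $\zeta$. Every edge bordering $U$ is an arch, and every other face is bounded and lies beneath one of these arches.
\end{lem}
\textit{Proof.} Suppose that $\Phi(\xi_0)=\infty$, with $\xi_0\in\R$. The image of the vertical half-line above $\xi_0$ then cuts off a domain $D$, containing the image of one of the two adjacent quadrants, say that with $\re\zeta>\xi_0$. Each component of $\{\xi>\xi_0:\Phi(\xi)\neq\infty\}$ is mapped onto a line in $D$. By Lemma \ref{lines} this line cuts off an ordinary face, and the component has length $2\pi$. Hence the components are the intervals between consecutive points $\xi_0+2\pi n$, $n\geq0$.

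Write $u=e^{i(\zeta-\xi_0)}$ and introduce the variable $s=\zeta-\xi_0+i\log(1-u)$. Then $e^{is}=u/(1-u)$, and $F$ is a M\"obius function of $e^{is}$. The face $U$ corresponds to the set $\re e^{is}>-1/2$. The components of the complement of this set lie in disjoint vertical strips, and the faces just found fill in all those sufficiently far to the right. So $\Phi$, as a function of $s$, continues analytically to $\{\im s>C\}\cup\{\re s>C\}$, with values in $H^+$. This is a sector of opening $3\pi/2$, and Schwarz' lemma gives $\Phi=O(|s|^{2/3})$ on its bisector, contradicting (\ref{lin}).

A small neighbourhood of a point of $\partial U$ meets $U$ in finitely many components, each with bounded pre-image under $\Phi$. Thus $\Phi$ tends to infinity with $\zeta$. An edge bordering $U$ also borders an ordinary face, so that $F$ is injective on it. It is therefore the image of an interval of length at most $2\pi$, and is an arch. The last assertion follows since $U$ is unbounded.
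\qed

Thus, as $\xi$ increases, $\Phi(\xi)$ moves from left to right along real segments and over arches.

\subsection{The case $\beta\in H^+$}

Here all faces other than $U$ are caps. Fix $R_0>|\beta|$ and let $\Omega=\{w\in H^+:|w|>R_0\}$. The branches of $F^{-1}$ mapping $\Omega$ into $U$ may be labelled $\phi_j$, where $\phi_j$ corresponds to the component of $T^{-1}(\Omega)$ adjacent to $(2j+1)\pi$. By Lemma \ref{noends} each $\phi_j$ is bounded and continuous up to the boundary, and $\phi_j\to\infty$ uniformly as $|j|\to\infty$.

For large $|j|$, therefore, $\phi_j$ maps $\Omega$ into itself, and its Denjoy-Wolff point $p_j$ is finite and of large modulus. As in Lemma \ref{pos}, $p_j$ is a pole of $f$. Conversely, each pole of modulus greater than $R_0$ in the closed upper half-plane is an attracting fixpoint of exactly one $\phi_j$. Hence the $p_j$ are distinct, and include all but finitely many of these poles.

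\subsection{The case $\beta\in H^-$}

Immediately beneath each arch bordering $U$ lies a bounded positive face, whose other edges bound caps, and there are no other positive faces. If $A$ is real put $t_0=\infty$. Otherwise let $t_0$ be the real number for which $At_0+B$ is real. Let $\xi_j=\xi_0+2\pi j$ be the real solutions of $T(\xi)=t_0$.

\begin{lem}\label{arches}
For large $|j|$ the point $\Phi(\xi_j)$ lies on an arch $e_j$ of weight $1$. The $e_j$ are distinct, and include all but finitely many of the arches bordering $U$.
\end{lem}
\textit{Proof.} If $t_0=\infty$ set $S(z)=z$ and $\Delta=f'$. Otherwise set $S(z)=1/(t_0-z)$ and $\Delta=(z-t_0)f'-f=(F-t_0)f'$. In either case $S$ preserves $H^+$, and (\ref{newton}) gives
\begin{equation}\label{delta}
d\log\Delta=\chi\,dw,\qquad w=S(F(z)),\qquad\chi=\frac1{S(z)-w}.
\end{equation}
The function $\Delta$ has no zeros or poles in $U$, and has a non-zero real limit in sectors. After a change of sign, if necessary, choose the branch of $\arg\Delta$ on $U$ which tends to $0$ in sectors.

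The half-plane $\im w<\im S(\beta)$ lifts to a domain in the $\zeta$-plane bounded by two curves from $i\infty$ to $\xi_j$. On it $\im\chi<0$ and $|\chi|\leq1/|\im w|$, so that by Lemma \ref{nev} the integral of $|\im\chi|$ along the boundary line is at most $\pi$. Hence $\arg\Delta$ decreases from $0$ to $-a_j$ as $w$ goes horizontally from $S(\beta)$ to $+\infty$, and increases from $0$ to $b_j$ as $w$ goes to $-\infty$, where $a_j,b_j>0$ and $a_j+b_j\leq\pi$.

For large $|j|$ the point $\Phi(\xi_j)$ is not a fixpoint of $F$, and so $w\Delta$, which is $zf'-f$ or $-f'$, is finite and non-zero there. Its argument is $-a_j$ modulo $\pi$, and so $\Phi(\xi_j)$ is non-real and lies on an arch $e_j$. These arches are distinct because $F$ is injective on each.

On $(\xi_j,\xi_{j+1})$ the variable $w$ decreases from $+\infty$ to $-\infty$, while $\Delta$ is finite and non-zero. By (\ref{delta}) and the continuity of $w\Delta$ at the endpoints, $\arg\Delta$ increases there from $-a_j$ to $b_{j+1}$, and does so strictly on arches. At real points it must therefore be $0$. Hence there is no arch between $e_j$ and $e_{j+1}$, and $\pi\omega(e_j)=a_j+b_j\leq\pi$.
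\qed

Let $V_j$ be the positive face beneath $e_j$, and $p_j$ the pole in its closure.

\section{Completion of the proof of Theorem \ref{thm1}}\label{end}

It remains to prove (\ref{poles}), and that $f$ has infinitely many zeros, in the three cases $\beta\in\RR$, $\beta\in H^+$ and $\beta\in H^-$. When $\beta\notin H^+$, set $R_0=0$ and $\Omega=H^+$, and let $\phi_j$ be the inverse map of $V_j$. Then in every case, for large $|j|$, the pole $p_j$ is the Denjoy-Wolff point of $\phi_j:\Omega\to\Omega$. The $p_j$ are distinct and omit only finitely many poles in the closed upper half-plane; a final relabelling to include these will not affect (\ref{poles}).

\begin{lem}\label{limit}
Let $|j|$ and $r_j>0$ tend to infinity along a sequence for which $\phi_j(r_jw)/r_j$ converges locally uniformly on $H^+$. Then the limit is a constant $a\in\RR$, and $p_j/r_j\to a$.
\end{lem}
\textit{Proof.} If the limit were not such a constant it would map $H^+$ into $H^+$. The points $z_j=\phi_j(ir_j)$ would then tend to infinity in a sector, with $F(z_j)/z_j$ tending to a finite non-zero limit, contrary to Lemma \ref{tract}. For the second assertion, conjugate $\phi_j$ by the map $(w+R_0^2/w)/r_j$ of $\Omega$ onto $H^+$ and apply Lemma \ref{dw}(c).
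\qed

\begin{lem}\label{local}
For large $|j|$ there is a closed real interval $I_j$, of centre $\re p_j$ and length $o(|p_j|)$, such that
\begin{equation}\label{localcount}
\omega(\phi_j(I_j))+\sum(n-1)=d(m+1)-1+o(1).
\end{equation}
Here $m$ and $d$ are as in Lemma \ref{pos} for $p_j$, and the sum is over the zeros of $f$ in $\phi_j(I_j)$. Furthermore, there are real $x_j$ with $x_j\leq x_{j+1}$ and $x_j\sim p_j$ as $|j|\to\infty$.
\end{lem}
\textit{Proof.} Put $r_j=|p_j|$ and $g_j(w)=\phi_j(r_jw)/r_j$. By Montel's theorem and Lemma \ref{limit}, $\im p_j=o(r_j)$ and $g_j-p_j/r_j\to0$ locally uniformly on $H^+$. Fix a small $\eta>0$. Since $g_j$ is univalent, $\iint(g_j^\#)^2\leq\pi$. Together with the local convergence and the Cauchy-Schwarz inequality, this shows that $\iint g_j^\#\to0$ over the upper half of the annulus $\eta<|w-\re p_j/r_j|<2\eta$. Hence $\phi_j(w)=\re p_j+o(r_j)$ on the whole of some semicircle of centre $\re p_j$ and radius between $\eta r_j$ and $2\eta r_j$. Let $I_j$ be its diameter.

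Integrate $\chi=1/(\phi_j(w)-w)$ around the half-disc, indented at real fixpoints, and take imaginary parts. The semicircle contributes $-\pi+o(1)$, and the diameter $-\pi\omega(\phi_j(I_j))$. The residue of $\chi$ is $-(m+1)$ at $p_j$ and $n-1$ at a zero of multiplicity $n\geq2$, while simple zeros contribute nothing. This gives (\ref{localcount}), and $\eta$ may now be allowed to tend to $0$ sufficiently slowly.

If $p_j$ is real take $x_j=p_j$. If not, but $\phi_j(I_j)$ contains a multiple zero of $f$, let $x_j\in I_j$ be such a zero. Otherwise (\ref{localcount}) gives $\omega(\phi_j(I_j))>2$. The edges involved have weight at most $1$, by Lemmas \ref{neg} and \ref{arches}, and so $\phi_j(I_j)$ contains a whole arch. When $\beta\in H^-$ this is not $e_j$, because $t_0\notin I_j$. In all cases, therefore, it bounds a cap, whose measure $\nu$ in (\ref{cauchy}) has mass $1$ and is supported in $I_j$. Expanding (\ref{cauchy}) at infinity gives $\phi(\infty)=\int t\,d\nu(t)\in I_j$. This point is real, and so lies on the base of the cap: take it as $x_j$.

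The $x_j$ are in the stated order because $x_j$ lies between the real endpoints of $\gamma_{2j}$ and $\gamma_{2j+1}$ when $\beta\in\RR$, between the endpoints of $e_j$ when $\beta\in H^-$, and between the first and last real points of $\Phi([2\pi j,2\pi(j+1)])$ when $\beta\in H^+$.
\qed

\begin{lem}
The poles satisfy (\ref{poles}).
\end{lem}
\textit{Proof.} Consider $j\to+\infty$, the other direction being similar, and put $a=2\pi/c$. By Lemma \ref{local} it suffices to find indices $j(N)\sim N$ such that $p_{j(N)}/N\to a$ as $N\to\infty$: monotonicity of the $x_j$ then does the rest.

Let $D_0=H^+$ if $\beta\in\RR$. Otherwise let $D_0$ be the half-plane containing $\beta$, slit along the segment from $\re\beta$ to $\beta$. Let $\psi_j:D_0\to H^+$ be the branch of $F^{-1}$ determined by $\Phi$ on the strip $2\pi j<\re\zeta<2\pi j+b$, where $b=\pi$ in the first case and $b=2\pi$ in the second. The $\psi_j$ have disjoint images, and $\psi_j=\phi_j$ on $\Omega$ unless $\beta\in H^-$.

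Let $\varepsilon=\varepsilon(N)\to0$, with $\varepsilon^2N\geq\log N$, and let $w_N\in D_0$ be the point with $\psi_j(w_N)=\Phi(2\pi j+b/2+i\varepsilon^2N)$ for all $j$. If $\varepsilon$ tends to $0$ slowly enough then (\ref{lin}) gives $\psi_j(w_N)/N\to a$, uniformly for $N\leq j\leq(1+\varepsilon)N$. Let $w_N'$ be whichever of $\pm iN$ lies in $D_0$. The hyperbolic distance in $D_0$ from $w_N$ to $w_N'$ is $O(\varepsilon^2N)$.

The functions $h_j=(\psi_j-iN)/(\psi_j+iN)$ have disjoint images in the unit disc, and so for some $j$ in the above range the image has area $O(1/(\varepsilon N))$. If $h$ is univalent on the unit disc, with image of area $\alpha$, then the Cauchy-Schwarz inequality applied to its Taylor series gives $\pi|h(r)-h(0)|^2\leq-\alpha\log(1-r^2)$. Hence $|h_j(w_N)-h_j(w_N')|^2=O(\varepsilon)$, and so $\psi_j(w_N')/N\to a$. Because $a$ is real, $\psi_j(Nw)/N\to a$ locally uniformly on the relevant half-plane. If $\beta\notin H^-$ then Lemma \ref{limit} completes the proof.

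Let $\beta\in H^-$ and $I=(3aN/4,5aN/4)$, with $N$ large. Suppose that $\psi_j$ is real on $I$. Reflection and Koebe's theorem then show that $\psi_j(Nw)/N$ is uniformly close to $a$ near $w=a$. So $\psi_j$ has a fixpoint in $I$, at which $\psi_j'<0$, and this is impossible since $F$ has no negative multipliers. Thus $\psi_j(I)$ meets an arch $e_l$, with $l=j+O(1)$. Since $F(e_l)$ contains $t_0$, the function $\psi_j$ maps one of the intervals $(aN/2,3aN/4)$, $(5aN/4,3aN/2)$ into $e_l$. Across this interval $\psi_j$ continues univalently as $\phi_l$. Koebe's theorem gives $\phi_l(Nw)/N\to a$, and so $p_l/N\to a$ by Lemma \ref{limit}.
\qed

\begin{lem}
The function $f$ has infinitely many zeros.
\end{lem}
\textit{Proof.} Assume the contrary, fix a large $j_0$, and let $N\to\infty$. Among $p_{j_0},\ldots,p_N$ let $N_1$ be real and $N_2$ non-real, so that $N_1+N_2=N+O(1)$. Let $K$ be the number of caps with base in $[x_{j_0},x_N]$.

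All fixpoints of $F$ in this interval are poles of $f$, and have multiplier greater than $1$. Hence, as $x$ traverses the interval, $F(x)$ winds $N_1+O(1)$ times around the circle $\RR$ in the increasing direction. Replace the base of each of the $K$ caps by its arch. Since $F$ maps a cap conformally onto $H^-$, each replacement increases the winding number by $1$. Along the new path it is therefore $N_1+K+O(1)$.

If $\beta\in\RR$ then $F$ omits $\beta$ on the new path, except possibly on the bases of caps containing its two endpoints. If $\beta\in H^-$ the same is true of $t_0$, by Lemma \ref{arches} and the injectivity of $F$ on $\partial V_j$. In these cases $N_1+K=O(1)$. But the proof of Lemma \ref{local} associates a separate cap with each non-real $p_j$, so that $K\geq N_2-O(1)$, a contradiction.

If $\beta\in H^+$ then the new path follows $\partial U$, and the winding number is $N+O(1)$. Thus $K=N_2+O(1)$. On the other hand each arch has weight $1$, and summing (\ref{localcount}) gives $K\geq N_1+3N_2-o(N)$. This contradiction completes the proof of the lemma, and of Theorem \ref{thm1}.
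\qed

\end{document}
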